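# Maximum likelihood is efficient for determinantal point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe one realization of a determinantal point process, possibly non-stationary, on a large domain. Under smoothness, identifiability and a Lindeberg-type condition, we prove that the model is locally asymptotically normal. The global maximizer of the exact likelihood is asymptotically normal and efficient, and has sub-Gaussian tails. Wilks' theorem and the Bernstein–von Mises theorem follow. We assume no mixing, no rate of decay of the kernel and no weak interaction. The results cover the inhomogeneous Gaussian, Whittle–Matérn and Cauchy models throughout the interior of their existence regions. We also solve the problem of Poinas and Lavancier on approximating the likelihood in $\mathbb R^d$.

## 1. Introduction

Determinantal point processes (DPPs) are standard models for repulsive point patterns. Their likelihood has been known since Macchi [Mac], and Lavancier, Møller and Rubak [LMR] proposed to fit them by maximum likelihood. Spatial data usually consist of a single pattern. In that setting, to our knowledge, even consistency of the maximum likelihood estimator (MLE) has not been proved for the standard continuous models. The log-likelihood contains the log-determinant of a large random matrix, which involves all the points at once and can be arbitrarily close to singular.

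**Previous results.**

* For one realization, the existing theory concerns substitutes for the likelihood: minimum contrast [BL], composite likelihood [FSS] and estimating functions. The most general result is that of Lavancier, Poinas and Waagepetersen [LPW], which uses the central limit theorem of [PDL]. For non-stationary kernels with polynomial decay, they show that a finite-range estimating equation has some asymptotically normal root. They note that the root need not be unique, and their estimators are not claimed to be efficient.
* Poinas and Lavancier [PL] introduced an explicit approximation of the stationary log-likelihood. They proved that its error is $o(\text{volume})$ on $\mathbb Z^d$, and left $\mathbb R^d$ as an open problem [PL, §3.4].
* For independent replications, the MLE on a fixed finite set is studied in [BMRU, HS]. Baraud [Ba] gives Hellinger risk bounds for other estimators on general spaces.
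* For Gibbs point processes, the classical results on asymptotic normality of the MLE [Mas, Je] assume weak interaction.

**What is new.** Theorem 1 gives the first-order likelihood theory for a single DPP on an arbitrary space. It identifies the optimal asymptotic covariance and shows that the global MLE attains it. It also shows that a bounded number of likelihood evaluations makes any root-$n$ consistent estimator efficient. Theorem 2 verifies the hypotheses for the standard inhomogeneous models. Theorem 3 solves the problem of [PL] and proves that the Fisher information per unit volume converges in the stationary case.

**Method.** The proof rests on two observations. First, the density is the squared norm of a vector-valued amplitude whose derivatives have dimension-free bounds (§3). Second, along a sufficiently rich set of directions, the first two derivatives of the log-likelihood are traces involving a random projection. Adding a point changes this projection by rank at most one. The observed information therefore concentrates, and this forces the score to be Gaussian (§4).

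## 2. Setting and results

Let $\mathcal X$ be a locally compact Polish space with a Radon measure $\mu$. Let $H$ be a separable complex Hilbert space, with inner product linear in the second argument. A *feature map* is a measurable $U:\mathcal X\to H$ with
$$\|U\|_2^2:=\int\|U(x)\|^2\,d\mu(x)<\infty .$$
We also write $U$ for the operator $f\mapsto\int f(x)U(x)\,d\mu(x)$ from $L^2(\mu)$ to $H$. Its Hilbert–Schmidt norm is $\|U\|_2$ and its operator norm is $\|U\|\le\|U\|_2$. The operator $K=U^*U$ has kernel $K(x,y)=\langle U(x),U(y)\rangle$, and every positive trace-class operator arises this way. We write $K[X]=(K(x,y))_{x,y\in X}$.

If $\|U\|\le 1$, there is a DPP $X$ with joint intensities $\rho^{(k)}=\det K[x_1,\dots,x_k]$, and $\mathbb E|X|=\|U\|_2^2$. If $\|U\|<1$, its density with respect to $\Lambda=\sum_{N\ge0}\mu^{\otimes N}/N!$ is [Mac, LMR]
$$p_U(X)=\det(1-UU^*)\det L[X],\qquad L(x,y)=\langle U(x),(1-UU^*)^{-1}U(y)\rangle. \tag{1}$$
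Here $L$ is the sum of the iterated kernels $K+K^2+\cdots$, so $p_U$ depends only on $K$.

### The general theorem

Let $\Theta\subset\mathbb R^q$ be compact, and let $\theta^*$ be an interior point. We consider models $(U_\theta)_{\theta\in\Theta}$ indexed by a real size parameter $n$, which tends to infinity along a sequence. In spatial applications $n$ is the volume of the window. The objects $\mathcal X,\mu,H,U_\theta$ may depend arbitrarily on $n$. Positive constants $c,C,c_0,\delta$ never depend on $n$, and all bounds are understood for large $n$.

Fix an integer $m\ge2$ with $m>q/2$. A statistic is *$M$-Lipschitz* if adding one point changes it by at most $M$.

**(A1) Smoothness.** On a fixed neighbourhood of $\Theta$, the map $\theta\mapsto U_\theta(x)$ is $C^1$ for each $x$. The map $\theta\mapsto U_\theta$ is $C^m$ for $\|\cdot\|_2$, with $\|\partial^\alpha U_\theta\|_2^2\le Cn$ for $0\le|\alpha|\le m$.

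**(A2) Interior point.** We have $\|U_\theta\|<1$ on $\Theta$. The ball $|\theta-\theta^*|\le\delta$ lies in $\Theta$, and $\|U_\theta\|\le1-\delta$ on it.

**(A3) Lindeberg condition.** For each $\varepsilon>0$ there is $M$, independent of $n$, with the following property. For each $i$ there are an operator $A$ on $H$ and a real function $b$ on $\mathcal X$, with $\|A\|,\|b\|_\infty\le M$, such that
$$\int\|\partial_iU_{\theta^*}(x)-AU_{\theta^*}(x)-b(x)U_{\theta^*}(x)\|^2\,d\mu(x)\le\varepsilon n .$$

**(A4) Identifiability.** For each $\theta\in\Theta$ there is a 1-Lipschitz statistic $F$ with $\mathbb E_\theta F-\mathbb E_{\theta^*}F\ge c_0n|\theta-\theta^*|$.

The constant $\delta$ may be arbitrarily small. Lemma 8 derives (A4) from separation of the joint intensities.

Condition (A3) cannot be dropped. Take $2n$ independent Bernoulli variables, half with mean $\frac12+\theta$ and half with mean $\theta^2$, and let $\theta^*=0$. The other conditions hold, but the law at $\theta=n^{-1/2}$ is not contiguous to the law at $0$.

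Write $\mathbb P=\mathbb P_{\theta^*}$ and
$$\ell_n(\theta)=\log p_{U_\theta}(X),\qquad \Delta_n=n^{-1/2}\nabla\ell_n(\theta^*),\qquad I_n=\operatorname{Cov}(\Delta_n).$$
Let $\hat\theta_n$ be any measurable global maximizer of $\ell_n$ on $\Theta$.

**Theorem 1.** *Assume (A1)–(A4).*

**(a) Local asymptotic normality.** *The eigenvalues of $I_n$ lie in $[c,C]$, and $I_n^{-1/2}\Delta_n\Rightarrow N(0,\mathrm{Id})$. For every $R$,*
$$\sup_{|u|\le R}\Big|\ell_n(\theta^*+u/\sqrt n)-\ell_n(\theta^*)-u^{\top}\Delta_n+\tfrac12u^{\top}I_nu\Big|\xrightarrow{\ \mathbb P\ }0. \tag{2}$$

**(b) The MLE.** *We have $\mathbb P(\sqrt n|\hat\theta_n-\theta^*|\ge r)\le Ce^{-cr^2}$ for all $r>0$, and*
$$\sqrt n(\hat\theta_n-\theta^*)=I_n^{-1}\Delta_n+o_{\mathbb P}(1).$$
*Hence $(nI_n)^{1/2}(\hat\theta_n-\theta^*)\Rightarrow N(0,\mathrm{Id})$, with convergence of all moments.*

**(c) Efficiency.** *Along any subsequence where $I_n\to I$, the MLE is regular and is locally asymptotically minimax for bounded continuous bowl-shaped losses. The limit law of every regular estimator has $N(0,I^{-1})$ as a convolution factor.*

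*Moreover, let $T$ be an $\mathbb R^q$-valued statistic with $\mathbb E_\theta|T|^2$ bounded near $\theta^*$. If $J=n^{-1}\partial_\theta\mathbb E_\theta T|_{\theta^*}$ is invertible, then*
$$J^{-1}\,(n^{-1}\operatorname{Cov}T)\,J^{-\top}\ \ge\ I_n^{-1}. \tag{3}$$

**(d) Wilks.** *If $\theta^*$ lies in an affine subspace $\Theta_0$ of codimension $k$, then $2(\max_\Theta\ell_n-\max_{\Theta\cap\Theta_0}\ell_n)\Rightarrow\chi^2_k$.*

**(e) Bernstein–von Mises.** *Take a bounded prior density on $\Theta$ that is continuous and positive at $\theta^*$. The total variation distance between the posterior and $N(\hat\theta_n,(nI_n)^{-1})$ tends to $0$ in probability.*

**(f) One-step estimation.** *Let $\tilde\theta_n=\theta^*+O_{\mathbb P}(n^{-1/2})$. Interpolate $\ell_n$ by a quadratic polynomial at the points $\tilde\theta_n+(e_i+e_j)/\sqrt n$, $0\le i\le j\le q$, where $e_0=0$ and $e_1,\dots,e_q$ is the standard basis. This polynomial has maximizer $\hat\theta_n+o_{\mathbb P}(n^{-1/2})$ and Hessian $-n(I_n+o_{\mathbb P}(1))$.*

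When $T$ is an estimating function evaluated at $\theta^*$, the left side of (3) is the asymptotic covariance obtained in [LPW]. So the MLE is asymptotically at least as precise as these estimators, whatever their order or weights.

### Inhomogeneous models in $\mathbb R^d$

Let $W\subset\mathbb R^d$ be compact windows of volume $n\to\infty$, and put $W_R=\{x:\operatorname{dist}(x,W^c)>R\}$. We assume $|W\setminus W_R|=o(n)$ for every $R$. The models of [LMR, LPW] are
$$K_\theta(x,y)=\sqrt{\rho_\beta(x)\rho_\beta(y)}\;\Gamma_\psi(x-y),\qquad \rho_\beta(x)=e^{\beta^{\top}z(x)},\qquad \Gamma_\psi(x)=\int e^{2\pi i\omega\cdot x}f_\psi(\omega)\,d\omega .$$
Here $\theta=(\beta,\psi)$, $f_\psi$ is a probability density, and the measurable covariates $z$ may depend on $n$.

**Theorem 2.** *Conditions (A1)–(A4), and hence Theorem 1, hold under the following assumptions.*

1. *$|z|\le C$ and $n^{-1}\int_Wzz^{\top}\ge c\,\mathrm{Id}$.*
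2. *$\|\rho_\beta\|_\infty\|f_\psi\|_\infty$ is at most $1$ on $\Theta$, and at most $1-c$ on a fixed neighbourhood of $\theta^*$.*
3. *$\psi\mapsto\sqrt{f_\psi}$ is $C^m$ into $L^2(\mathbb R^d)$ on a neighbourhood of the parameter set.*
4. *$|\Gamma_\psi|\not\equiv|\Gamma_{\psi^*}|$ for $\psi\ne\psi^*$, and the functions $\partial_{\psi_i}|\Gamma_\psi|^2$ are linearly independent at $\psi^*$.*

*Assumptions 3 and 4 hold for the Gaussian, Whittle–Matérn and Cauchy families, with the range and shape parameters unknown.*

The bound by $1$ in assumption 2 is the usual existence condition. Thus the likelihood may be maximized up to the boundary of the existence region.

### The stationary approximation

Now let $K_\theta(x,y)=k_\theta(x-y)$, where $k_\theta$ has Fourier transform $\varphi_\theta$. The approximation of [PL] is
$$\tilde\ell_n(\theta)=n\int\log(1-\varphi_\theta)+\log\det\tilde L_\theta[X],\qquad \tilde L_\theta(x,y)=\int e^{2\pi i\omega\cdot(x-y)}\frac{\varphi_\theta(\omega)}{1-\varphi_\theta(\omega)}\,d\omega .$$
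We use the following condition, which is implied by the hypotheses of [PL] transposed to $\mathbb R^d$.

**(S)** The function $\varphi_\theta(\omega)$ is jointly continuous and $0<\varphi_\theta\le1-\delta$. Also $\sup_\theta k_\theta(0)<\infty$, and $\sup_\theta\int_{|x|>R}|k_\theta|^2\to0$ as $R\to\infty$.

**Theorem 3.** *Assume (S).*

**(a)** *$n^{-1}\sup_\Theta|\tilde\ell_n-\ell_n|\to0$ in probability. The convergence is almost sure if $\sum e^{-\varepsilon|W|}<\infty$ along the sequence of windows for every $\varepsilon>0$.*

**(b)** *Suppose also that the assumptions of Theorem 2 hold, with $z\equiv1$. Then every maximizer of $\tilde\ell_n$ is consistent, and $I_n$ converges to a positive definite matrix $I(\theta^*)$ that does not depend on the windows. In particular,*
$$\sqrt{|W|}\,(\hat\theta_n-\theta^*)\Rightarrow N(0,I(\theta^*)^{-1}).$$

Two questions are not settled here. We do not obtain a limit law for the maximizer of $\tilde\ell_n$. Also, the Bessel kernel simulated in [LPW] has a discontinuous spectral density and violates assumption 3. For it we prove only that the MLE converges at rate $\sqrt{\log n/n}$ (Proposition 9).

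### Standard facts

We use the concentration inequality of Pemantle and Peres [PP, Theorem 3.5]. For a DPP with Hermitian kernel and $\mathbb E|X|<\infty$, and a 1-Lipschitz statistic $F$,
$$\mathbb P(|F-\mathbb EF|\ge a)\le5\exp\Big(-\frac{a^2}{16(a+2\mathbb E|X|)}\Big). \tag{4}$$
The Euclidean case implies the general one, since $\mu$ is an image of Lebesgue measure on an interval.

The number of points in a set is a sum of independent Bernoulli variables [HKPV]. Keeping each point independently with probability $s$ gives the DPP with feature map $\sqrt s\,U$.

Finally, let $(h_j)$ be an orthonormal eigenbasis of $UU^*$, with eigenvalues $\lambda_j$. The Cauchy–Binet formula turns (1) into
$$p_U(X)=\sum_{|\mathcal J|=|X|}\ \prod_{j\notin\mathcal J}(1-\lambda_j)\ \big|\det(\langle h_j,U(x)\rangle)_{j\in\mathcal J,\,x\in X}\big|^2 .$$
Consequently, for every $X$ and $0<s\le1$,
$$p_U(X)\le s^{-|X|}\,p_{\sqrt sU}(X)\le\det K[X]. \tag{5}$$

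## 3. Dimension-free smoothness

Let $\mathcal U_\eta$ be the set of feature maps with $\|U\|<1-\eta$. It is convex and open for $\|\cdot\|_2$. Let $\wedge H$ be the Hilbert direct sum of the exterior powers of $H$, normalized so that $\|v_1\wedge\dots\wedge v_N\|^2=\det(\langle v_i,v_j\rangle)$. No constant in this section depends on $\|U\|_2$.

**Lemma 4.** *For each $U_0\in\mathcal U_\eta$ there is a smooth map $U\mapsto\Psi_U$ from $\mathcal U_\eta$ to the unit sphere of $L^2(\Lambda;\wedge H)$ such that $\|\Psi_U(X)\|^2=p_U(X)$. On the set $\|U-U_0\|_2\le R$, its real Fréchet derivatives of order at most $m$ are bounded by $C(\eta,R,m)$. For fixed $X$, the vector $\Psi_U(X)$ is a smooth function of the operator $U$ and the vectors $U(x)$, $x\in X$.*

*Proof.* Put
$$V(U)=(1-UU^*)^{-1/2}U=\sum_{j\ge0}c_j(UU^*)^jU,\qquad 0<c_j\le1 .$$
For $k\ge1$, the $k$th derivative of the $j$th term in directions $D_1,\dots,D_k$ is a sum of at most $(2j+1)^k$ products. Each has Hilbert–Schmidt norm at most $(1-\eta)^{2j+1-k}\prod_i\|D_i\|_2$. So the $k$th derivative of $U\mapsto V(U)$ is bounded on $\mathcal U_\eta$ by $C(\eta,k)$.

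For any feature map $V$, define $\Phi_V(x_1,\dots,x_N)=V(x_1)\wedge\dots\wedge V(x_N)$. The $N$-point component is a homogeneous polynomial in $V$, of norm at most $\|V\|_2^N/\sqrt{N!}$. Hence $V\mapsto\Phi_V$ is an entire map into $L^2(\Lambda;\wedge H)$. Fredholm's expansion gives
$$\|\Phi_V\|^2=e^{g(V)},\qquad g(V)=\log\det(1+V^*V).$$
For $V=V(U)$, formula (1) reads $p_U(X)=\|\Phi_V(X)\|^2/\|\Phi_V\|^2$.

With $G=(1+V^*V)^{-1}$, we have
$$g'(V)D=2\operatorname{Re}\operatorname{tr}(GV^*D),$$
$$g''(V)[D,D]=2\operatorname{tr}(GD^*D)-\|G^{1/2}(V^*D+D^*V)G^{1/2}\|_2^2 .$$
Since $\|G\|\le1$ and $\|G^{1/2}V^*\|\le1$, it follows that $|g''(V)[D,D]|\le4\|D\|_2^2$.

Let $V_0=V(U_0)$, and define the entire map
$$\Xi(D)=\exp\Big(-\tfrac12g(V_0)-\operatorname{tr}\big((1+V_0^*V_0)^{-1}V_0^*D\big)\Big)\,\Phi_{V_0+D}.$$
Taylor's formula for $g$ gives
$$e^{-\|D\|_2^2}\le\|\Xi(D)\|\le e^{\|D\|_2^2}.$$
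By Cauchy's estimates, each derivative of $\Xi$ is bounded on a ball about $0$ in terms of its order and the radius alone. By the lower bound, the same holds for $\Xi/\|\Xi\|$. Take $\Psi_U=\Xi(D)/\|\Xi(D)\|$ with $D=V(U)-V_0$. ∎

Define the score $S_U(D)=\partial_t\log p_{U+tD}(X)|_{t=0}$ where $p_U(X)>0$. It is real-linear in $D$. Under (A1), the chain rule gives $\partial_i\ell_n(\theta^*)=S_{U_{\theta^*}}(\partial_iU_{\theta^*})$.

**Lemma 5.** *Let $U\in\mathcal U_\eta$.*

**(a)** *If $\|U'\|<1$, then $\|\sqrt{p_U}-\sqrt{p_{U'}}\|_{L^2(\Lambda)}\le C_\eta\|U-U'\|_2$.*

**(b)** *$\mathbb E_US_U(D)=0$ and $\mathbb E_US_U(D)^2\le C_\eta\|D\|_2^2$.*

**(c)** *Let $t\mapsto U_t$ be a $C^m$ map from $\{t\in\mathbb R^q:|t|<2\}$ to $\mathcal U_\eta$, with $t\mapsto U_t(x)$ continuous for each $x$. Suppose its derivatives of orders $1,\dots,m$ are bounded by $R$ in $\|\cdot\|_2$. Then there is $w$ with $\|w\|_{L^2(\Lambda)}\le C(\eta,R,m,q)$ such that, for almost every $X$,*
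$$\big|\sqrt{p_{U_t}(X)}-\sqrt{p_{U_{t'}}(X)}\big|\le w(X)\,|t-t'|^{1/4}\qquad\text{for all }|t|,|t'|\le1 .$$

Part (a) is close to the Hellinger bounds of [Ba]. Part (b) is the usual bound on Fisher information by the derivative of a wave function [BC].

*Proof.* (a) If $\|U-U'\|_2<\eta/2$, apply Lemma 4 in $\mathcal U_{\eta/2}$ and the reverse triangle inequality. Otherwise, use that the left side is at most $\sqrt2$.

(b) Let $\dot\Psi$ be the derivative of $\Psi$ at $U$ in direction $D$. The pointwise and $L^2$ derivatives agree almost everywhere, so
$$S_U(D)\,p_U(X)=2\operatorname{Re}\langle\Psi_U(X),\dot\Psi(X)\rangle .$$
The integral vanishes because $\|\Psi\|\equiv1$. Also $\mathbb E_US_U(D)^2\le4\|\dot\Psi\|^2$.

(c) Let $\chi$ be smooth, supported in $|t|<2$, and equal to $1$ on $|t|\le1$. Let $a_k$, $k\in\mathbb Z^q$, be the Fourier coefficients of $t\mapsto\chi(t)\Psi_{U_t}$ on $[-\pi,\pi]^q$. By Lemma 4 and Parseval's identity, the function
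$$w_0(X)^2=\sum_k(1+|k|)^{2m}\|a_k(X)\|^2$$
has integral at most $C$. By Fubini's theorem, for almost every $X$ the $a_k(X)$ are the Fourier coefficients of the continuous function $t\mapsto\chi(t)\Psi_{U_t}(X)$. Since $2m-\frac12>q$, Cauchy–Schwarz gives
$$\sum_k(1+|k|)^{1/4}\|a_k(X)\|\le Cw_0(X).$$
So this function is $\frac14$-Hölder with constant $Cw_0(X)$, and so is its norm. ∎

## 4. The local expansion

We first treat directions for which the error in (A3) is zero. Write $Ub$ for the feature map $x\mapsto b(x)U(x)$.

**Proposition 6.** *Let $U\in\mathcal U_\eta$, $\|U\|_2^2\le Cn$ and $\|A\|,\|b\|_\infty\le M$, where $U,A,b$ may depend on $n$ and $b$ is real. Put*
$$U^h(x)=e^{hb(x)}(1+hA)U(x),\qquad Y=n^{-1/2}S_U(AU+Ub),\qquad\sigma_n^2=\mathbb E_UY^2 .$$
*Under $\mathbb P_U$, we have $\mathbb Ee^{itY}-e^{-t^2\sigma_n^2/2}\to0$ for every real $t$, and*
$$\log(p_{U^{1/\sqrt n}}/p_U)=Y-\tfrac12\sigma_n^2+o_{\mathbb P}(1).$$
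*Moreover, for $|h|\le h_0(\eta,M)$, with an $O$ term uniform in $n$,*
$$n^{-1}\mathbb E\log(p_{U^h}/p_U)=-\tfrac12h^2(\sigma_n^2+o(1))+O(|h|^3). \tag{6}$$

*Proof.* The operator $U^h(U^h)^*=(1+hA)Ue^{2hb}U^*(1+hA)^*$ has norm bounded away from $1$ for $|h|\le h_0$. Its first three derivatives in $h$ are $O(1)$ in operator norm and $O(n)$ in trace norm. Hence the first three derivatives of
$$a(h)=\log\det(1-U^h(U^h)^*)$$
are $O(n)$. Put $G_h=(1+hA)^*(1-U^h(U^h)^*)^{-1}(1+hA)$. In operator norm,
$$G_0^{-1/2}G_hG_0^{-1/2}=1+hB_1+h^2B_2+O(|h|^3), \tag{7}$$
where $B_1,B_2$ are self-adjoint and uniformly bounded.

The $L$-kernel of $U^h$ is $e^{hb(x)+hb(y)}\langle U(x),G_hU(y)\rangle$. In particular, $p_{U^h}$ and $p_U$ have the same zeros.

Let $P_X$ be the orthogonal projection onto the span of the vectors $G_0^{1/2}U(x)$, $x\in X$. When $p_U(X)>0$, the ratio of the Gram determinants for $G_h$ and $G_0$ is the determinant of the compression of (7) to this span, which has dimension $|X|$. Expanding its logarithm gives
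$$\log(p_{U^h}/p_U)=hT_1+h^2T_2+O\big(|h|^3(n+|X|)\big), \tag{8}$$
where
$$T_1=a'(0)+2\sum_{x\in X}b(x)+\operatorname{tr}(P_XB_1),$$
$$T_2=\tfrac12a''(0)+\operatorname{tr}(P_XB_2)-\tfrac12\operatorname{tr}(P_XB_1P_XB_1).$$
These formulas define $T_1$ and $T_2$ for all configurations. Adding a point adds to $P_X$ a projection of rank at most one. Therefore **$T_1$ and $T_2$ are $C$-Lipschitz**, however ill-conditioned $L[X]$ may be.

By the chain rule $T_1=\sqrt n\,Y$, which has mean zero. The numbers $\tau_n=-2\mathbb ET_2/n$ are bounded. For fixed real $t$, (8) gives
$$\log(p_{U^{t/\sqrt n}}/p_U)=tY-\tfrac12t^2\tau_n+R_n,$$
$$|R_n|\le\frac{t^2|T_2-\mathbb ET_2|}{n}+\frac{C|t|^3(n+|X|)}{n^{3/2}}.$$
Apply (4) to $T_1$, $T_2$ and $|X|$. It shows that $R_n\to0$ in probability, and that every fixed exponential moment of $|Y|$ and $|R_n|$ is bounded for large $n$. The likelihood ratio has expectation $1$, so
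$$e^{t^2\tau_n/2}=\mathbb Ee^{tY+R_n}=\mathbb Ee^{tY}+o(1).$$

Consider a subsequence where $\tau_n\to\tau$. Jensen's inequality gives $\tau\ge0$. Convergence of the moment generating functions gives $Y\Rightarrow N(0,\tau)$ and $\sigma_n^2\to\tau$. Thus $\sigma_n^2-\tau_n\to0$ along the full sequence, and the first two claims follow. Taking expectations in (8) gives (6). ∎

Deducing normality of the score from concentration of the observed information is a classical device; see Sweeting [Sw].

Now assume (A1)–(A3). Write $U=U_{\theta^*}$ and $Z(u)=p_{U_{\theta^*+u/\sqrt n}}(X)/p_U(X)$. By Lemma 5(b), $\mathbb E\Delta_n=0$ and $I_n\le C\,\mathrm{Id}$.

Fix $u$ and $\varepsilon\in(0,1)$. By (A3), choose $A$ and $b$, bounded uniformly in $n$, with
$$\Big\|\sum_iu_i\partial_iU_{\theta^*}-AU-Ub\Big\|_2\le\varepsilon\sqrt n .$$
Taylor's formula and (A1) give $\|U_{\theta^*+u/\sqrt n}-U^{1/\sqrt n}\|_2\le\varepsilon+o(1)$. By Lemma 5(a) and (b),
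$$\Big\|\sqrt{Z(u)}-\sqrt{p_{U^{1/\sqrt n}}/p_U}\Big\|_{L^2(\mathbb P)}\le C\varepsilon+o(1),\qquad\|u^{\top}\Delta_n-Y\|_{L^2(\mathbb P)}\le C\varepsilon,$$
where $C$ does not depend on $\varepsilon$. In particular $|\sigma_n^2-u^{\top}I_nu|\le C\varepsilon$. Apply Proposition 6, let $n\to\infty$, and then let $\varepsilon\to0$. We obtain
$$\mathbb Ee^{iu^{\top}\Delta_n}-e^{-u^{\top}I_nu/2}\to0,\qquad\sqrt{Z(u)}-\zeta(u)\xrightarrow{\ \mathbb P\ }0, \tag{9}$$
where $\zeta(u)=\exp(\frac12u^{\top}\Delta_n-\frac14u^{\top}I_nu)$.

To make this uniform, apply Lemma 5(c) to $t\mapsto U_{\theta^*+Rt/\sqrt n}$. Since $\mathbb E(w^2/p_U)\le C$, the $\frac14$-Hölder constant of $\sqrt Z$ on $|u|\le R$ is bounded in probability. The same is true of $\zeta$. A finite net argument gives $\sup_{|u|\le R}|\sqrt Z-\zeta|\to0$ in probability. Since $\sup_{|u|\le R}1/\zeta$ is bounded in probability, we may take logarithms. This proves (2).

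## 5. The global bound and the proof of Theorem 1

The next result follows the strategy of Ibragimov and Has'minskii [IH]. It does not use (A3).

**Proposition 7.** *Assume (A1), (A2) and (A4). There are events $\Omega_n$ and random variables $M_n$, with $\mathbb P(\Omega_n^c)\le Ce^{-cn}$ and $\mathbb E[M_n1_{\Omega_n}]\le C$, such that*
$$\sqrt{Z(u)}\le M_ne^{-c|u|^2}\qquad\text{for all }u\in\sqrt n(\Theta-\theta^*). \tag{10}$$

*Proof.* For $\theta=\theta^*+u/\sqrt n$, put $Z_s(u)=p_{\sqrt sU_\theta}/p_{U_{\theta^*}}$. In the *near region* $|u|\le\delta\sqrt n$ we take $s=1$. In the *far region* $|u|>\delta\sqrt n$, the norm $\|U_\theta\|$ may approach $1$, and we take a constant $s<1$ to be fixed in Step 3. We require from the start that $(1-s)\sup_\theta\mathbb E_\theta|X|\le c_0\delta n/2$.

*Step 1: one parameter value.* Let $F$ be as in (A4). Thinning changes its mean by at most $(1-s)\mathbb E_\theta|X|$. So in both regions, its means under $\sqrt sU_\theta$ and $U_{\theta^*}$ differ by at least $c_0\sqrt n|u|/2$.

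Let $B$ be the event that $F$ exceeds the midpoint of these means. By (4) and $|u|\le C\sqrt n$, both $\mathbb P(B)$ and $\mathbb P_{\sqrt sU_\theta}(B^c)$ are at most $5e^{-2c_1|u|^2}$, where $c_1>0$ does not depend on $s$. Cauchy–Schwarz on $B$ and on $B^c$ gives
$$\mathbb E\sqrt{Z_s(u)}\le2\sqrt5\,e^{-c_1|u|^2}. \tag{11}$$

*Step 2: the supremum.* Take a maximal $\kappa$-separated subset of the region. Cover the region by its intersections with the balls of radius $\kappa$ about these points, which we call cells. At most $(1+2r/\kappa)^q$ centres lie in $|u|\le r$.

For a centre $u_0$, consider the path
$$t\mapsto\sqrt s\,U_{\theta^*+(u_0+\kappa t)/\sqrt n},\qquad|t|<2 .$$
Choose $\kappa\le1$ small, depending on $s$ but not on $n$. By (A1), the path is well defined and its derivatives of orders $1,\dots,m$ are at most $C\kappa$. At $t=0$ its operator norm is at most $1-\delta$ in the near region and $\sqrt s$ in the far region. So it stays in a fixed $\mathcal U_\eta$, and Lemma 5(c) applies.

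For $\tau\le1$, the cell has a $\kappa\tau$-net consisting of at most $C\tau^{-q}$ of its points. Use (11) on the net and Lemma 5(c) between net points:
$$\mathbb E\sup_{\text{cell}}\sqrt{Z_s}\le C\tau^{-q}e^{-c_1|u_0|^2/2}+C_s\tau^{1/4}.$$
With $\tau=e^{-c_1|u_0|^2/(4q)}$, this is at most $C_se^{-c_1|u_0|^2/(16q)}$. Put $c=c_1/(100q)$, which does not depend on $s$. Summing over the cells gives
$$\mathbb E\sup_{\text{region}}e^{2c|u|^2}\sqrt{Z_s(u)}\le C_s. \tag{12}$$

*Step 3: removing the thinning.* Let $\Omega_n=\{|X|\le C_1n\}$. For $C_1$ large, (4) shows that $\mathbb P(\Omega_n^c)$ is exponentially small. Fix $s<1$ so close to $1$ that also $s^{-C_1/2}\le e^{c\delta^2}$. On $\Omega_n$, inequality (5) gives $\sqrt{Z(u)}\le e^{c|u|^2}\sqrt{Z_s(u)}$ throughout the far region. The proposition follows from (12), with $M_n=\sup_ue^{c|u|^2}\sqrt{Z(u)}$. ∎

### Proof of Theorem 1

**(a)** It remains to bound $I_n$ from below. Suppose $I_n\to I$ along a subsequence. By (9), $\sqrt{Z(u)}1_{\Omega_n}$ converges in law to a variable with mean $e^{-u^{\top}Iu/8}$. Fatou's lemma and (10) give
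$$e^{-u^{\top}Iu/8}\le Ce^{-c|u|^2}\qquad\text{for every }u .$$
Letting $|u|\to\infty$ yields $I\ge8c\,\mathrm{Id}$. The central limit theorem now follows from (9).

**(b)** Put $\hat u=\sqrt n(\hat\theta_n-\theta^*)$. Since $Z(\hat u)\ge1$, (10) gives $M_n\ge e^{c|\hat u|^2}$. By Markov's inequality,
$$\mathbb P(|\hat u|\ge r)\le Ce^{-cr^2}+Ce^{-cn}.$$
As $|\hat u|^2\le Cn$, the second term can be absorbed in the first.

Both $\hat u$ and $v=I_n^{-1}\Delta_n$ are bounded in probability. By (2),
$$0\le\log Z(\hat u)-\log Z(v)=-\tfrac12(\hat u-v)^{\top}I_n(\hat u-v)+o_{\mathbb P}(1).$$
Hence $\hat u-v\to0$ in probability. The tail bound gives convergence of moments.

**(c)** Regularity follows from (a), (b) and Le Cam's third lemma. The optimality statements are then the Hájek–Le Cam convolution and minimax theorems for locally asymptotically normal experiments [VW, §3.11].

For (3), write $\Psi_\theta=\Psi_{U_\theta}$. For each coordinate $T_j$,
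$$\mathbb E_\theta T_j-\mathbb E_{\theta^*}T_j=\operatorname{Re}\langle\Psi_\theta-\Psi_{\theta^*},\,T_j(\Psi_\theta+\Psi_{\theta^*})\rangle .$$
As $\theta\to\theta^*$, the difference quotients of the first factor converge in norm. The second factor is bounded in $L^2$ and converges pointwise, hence weakly. Thus $\partial_i\mathbb E_\theta T_j|_{\theta^*}=\mathbb E[T_j\,\partial_i\ell_n(\theta^*)]$, that is, $\operatorname{Cov}(T,\Delta_n)=\sqrt nJ$. Positivity of the joint covariance matrix gives $\operatorname{Cov}T\ge nJI_n^{-1}J^{\top}$.

**(d)** The argument of (b) also applies to the constrained maximizer. So the statistic equals $|\Pi_nI_n^{-1/2}\Delta_n|^2+o_{\mathbb P}(1)$, where $\Pi_n$ is a deterministic orthogonal projection of rank $k$.

**(e)** Let $\pi$ be the prior density, and set $Z=0$ outside $\sqrt n(\Theta-\theta^*)$. Use (2) on $|u|\le R$. Outside this ball, use (10) and the lower bound on $I_n$. Letting $R\to\infty$ gives
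$$\int\big|Z(u)\,\pi(\theta^*+u/\sqrt n)-\zeta(u)^2\,\pi(\theta^*)\big|\,du\xrightarrow{\ \mathbb P\ }0 .$$
The function $\zeta^2$ is proportional to the $N(v,I_n^{-1})$ density, and its integral is bounded below. Normalize and use (b).

**(f)** In the variable $u$, the nodes are a translate of a fixed set on which quadratic interpolation is unique. The translation is bounded in probability. By (2), the coefficients of the interpolant differ by $o_{\mathbb P}(1)$ from those of $\ell_n(\theta^*)+u^{\top}\Delta_n-\frac12u^{\top}I_nu$. Both claims follow from (a) and (b). ∎

## 6. Proof of Theorem 2

We first give a general criterion for (A4).

**Lemma 8.** *Assume (A2). Let $\mathcal Q$ be a family of at most $Cn$ disjoint measurable subsets of $\mathcal X$. Suppose that the restriction of $K_\theta$ to each $Q\in\mathcal Q$ has a feature map $U^Q_\theta$ with*
$$\|U^Q_\theta\|_2\le C,\qquad\|U^Q_\theta-U^Q_{\theta^*}\|_2\le C|\theta-\theta^*| .$$
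*Suppose also that, for a fixed $k_0$ and all $\theta$,*
$$\sum_{Q\in\mathcal Q}\sum_{k\le k_0}\|\rho^{(k)}_\theta-\rho^{(k)}_{\theta^*}\|_{L^1(Q^k)}\ge cn|\theta-\theta^*|. \tag{13}$$
*Then (A4) holds.*

*Proof.* Let $T_Q$ be the sum of $\operatorname{sign}(\rho^{(k)}_\theta-\rho^{(k)}_{\theta^*})$ over all $k\le k_0$ and all ordered $k$-tuples of distinct points of $X\cap Q$. Then $\sum_Q(\mathbb E_\theta-\mathbb E_{\theta^*})T_Q$ is the left side of (13). The count $|X\cap Q|$ is a Bernoulli sum with bounded mean, so $T_Q$ has bounded fourth moment under both laws.

Let $T_Q^M$ be $T_Q$ clipped to $[-M,M]$. Then $T_Q-T_Q^M$ has second moment at most $C/M^2$ under both laws. Let $p,p_*$ be the two densities of $X\cap Q$. By Cauchy–Schwarz and Lemma 5(a),
$$|(\mathbb E_\theta-\mathbb E_{\theta^*})(T_Q-T^M_Q)|\le\|\sqrt p-\sqrt{p_*}\|\;\|(T_Q-T^M_Q)(\sqrt p+\sqrt{p_*})\|\le\frac{C|\theta-\theta^*|}{M}.$$
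For a large constant $M$, the 1-Lipschitz statistic $F=(2M)^{-1}\sum_QT^M_Q$ therefore satisfies (A4). ∎

For Theorem 2, take $H=L^2(\mathbb R^d,d\omega)$ and
$$U_\theta(x)(\omega)=\sqrt{\rho_\beta(x)f_\psi(\omega)}\;e^{-2\pi i\omega\cdot x}.$$

**(A1)** follows from assumptions 1 and 3.

**(A2).** For $0\ne g\in L^2(W)$,
$$\|U_\theta g\|^2=\int f_\psi\,\big|\widehat{\sqrt{\rho_\beta}\,g}\big|^2<\|f_\psi\|_\infty\|\rho_\beta\|_\infty\|g\|^2 .$$
The inequality is strict because the Fourier transform is analytic, hence nonzero almost everywhere, while $f_\psi$ is not constant. A compact operator attains its norm, so assumption 2 gives (A2).

**(A3).** For $\beta_i$, take $A=0$ and $b=z_i/2$. For $\psi_i$, put $f=f_{\psi^*}$ and $g=\partial_{\psi_i}\sqrt{f_\psi}|_{\psi^*}$. On $\{f=0\}$ the two one-sided difference quotients have opposite signs, so $g=0$ almost everywhere there. Take $b=0$, and let $A$ multiply by $g/\sqrt f$ on $\{f>0,\ |g|\le M\sqrt f\}$ and by $0$ elsewhere. The error in (A3) is at most
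$$Cn\int g^2\,1\{|g|>M\sqrt f\},$$
and the integral tends to $0$ as $M\to\infty$.

**(A4).** Consider the functions
$$\frac{|\Gamma_\psi|^2-|\Gamma_{\psi^*}|^2}{|\psi-\psi^*|},\qquad\psi\ne\psi^*,$$
together with the derivatives of $|\Gamma_\psi|^2$ at $\psi^*$ in all unit directions. They form a compact set of continuous functions for locally uniform convergence. By assumption 4, this set does not contain $0$. It is therefore covered by the increasing open sets $\{h:\iint_{[0,R]^d\times[0,R]^d}|h(x-y)|\,dx\,dy>1/R\}$, and so lies in one of them.

For this $R$, let $\mathcal Q$ consist of the grid cubes of side $R$ contained in $W$. They cover all but $o(n)$ of its volume, and the restricted feature maps satisfy the bounds of Lemma 8. Let $S_k$ be the contribution of order $k$ to (13). We have
$$|\rho_\beta-\rho_{\beta^*}|\ge c\,|(\beta-\beta^*)^{\top}z|\ge c'\,\frac{|(\beta-\beta^*)^{\top}z|^2}{|\beta-\beta^*|},$$
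so assumption 1 gives $S_1\ge cn|\beta-\beta^*|$. Since $\rho^{(2)}_\theta(x,y)=\rho_\beta(x)\rho_\beta(y)(1-|\Gamma_\psi(x-y)|^2)$, the choice of $R$ gives
$$S_2\ge cn|\psi-\psi^*|-Cn|\beta-\beta^*| .$$
Adding a small multiple of the second bound to the first proves (13) with $k_0=2$.

**The standard families.** With $\alpha,\nu>0$, they are given by

* Gaussian: $\Gamma(x)=e^{-|x|^2/\alpha^2}$;
* Whittle–Matérn: $f(\omega)\propto(1+4\pi^2\alpha^2|\omega|^2)^{-\nu-d/2}$;
* Cauchy: $\Gamma(x)=(1+|x|^2/\alpha^2)^{-\nu-d/2}$.

Each parameter derivative of $\sqrt f$ is $\sqrt f$ times a polynomial in the ratios $\partial^\gamma f/f$. So assumption 3 holds if these ratios have moments of all orders under $f$, locally uniformly in $\psi$. This is immediate for the first two families. In the Cauchy family, $f$ is a mixture of Gaussian densities against a gamma density $g_\psi$. Then $\partial^\gamma f/f$ is a conditional expectation of $\partial^\gamma g_\psi/g_\psi$, and Jensen's inequality gives the moment bounds.

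In all three families $\Gamma>0$. So assumption 4 reduces to injectivity and to linear independence of the parameter derivatives, for $\Gamma$ or equivalently for $f$. These can be read from the formulas above: the logarithmic derivative in $\nu$ is unbounded, while in the same family the one in $\alpha$ is bounded and nonzero. This proves Theorem 2. ∎

**Proposition 9 (Bessel-type kernels).** *Let $\Gamma_\alpha(x)=\Gamma_1(x/\alpha)$, $\alpha>0$, where $f_1$ is bounded and compactly supported. Under assumptions 1 and 2, if $\operatorname{diam}W\le n^C$, then $\hat\theta_n-\theta^*=O_{\mathbb P}(\sqrt{\log n/n})$.*

*Proof.* Use the feature maps $\sqrt{\rho_\beta(x)f_1(\omega)}\,e^{-2\pi i\omega\cdot(x-x_0)/\alpha}$. Condition (A2) depends only on the kernel and holds as before. Assumption 4 holds because $\Gamma_1$ is smooth, equals $1$ at $0$ and vanishes at infinity. Choosing $x_0$ separately in each cube, we get (A4) from Lemma 8 as before.

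On the whole window, with $x_0\in W$, the derivative bounds of (A1) hold with a power of $n$ in place of $n$. The proof of Proposition 7 then applies with $\kappa=n^{-N}$ for a large constant $N$. Only the number of cells changes, so (10) holds with $\mathbb E[M_n1_{\Omega_n}]\le Cn^{Nq}$. Hence $c|\hat u|^2\le\log M_n=O_{\mathbb P}(\log n)$. ∎

## 7. Proof of Theorem 3

We omit $\theta$ from the notation; all estimates are uniform in it. Let $\mathcal K$ be convolution by $k$ on $H=L^2(\mathbb R^d)$. Let $U(x)$ have Fourier transform $\sqrt{\varphi(\omega)}\,e^{-2\pi i\omega\cdot x}$, so that $UU^*=\mathcal K^{1/2}1_W\mathcal K^{1/2}$. Then $L$ and $\tilde L$ are the Gram kernels of the vectors $U(x)$ for the inner products defined by
$$G=(1-UU^*)^{-1}\quad\text{and}\quad\tilde G=(1-\mathcal K)^{-1},\qquad\text{where}\quad1\le G\le\tilde G\le\delta^{-1}. \tag{14}$$

**Boundary estimate.** With $N=\mathcal K^{1/2}1_{W^c}\mathcal K^{1/2}$, the resolvent identity gives
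$$\tilde G-G=\tilde GN\tilde G-\tilde GNGN\tilde G\le\tilde GN\tilde G .$$
Let $l_s$ have Fourier transform $\varphi/(1-s\varphi)$. Apply this inequality to the kernel $sk$, $0<s\le1$, whose $L$-kernels we denote by $L_s$ and $\tilde L_s$. It gives
$$0\le\tilde L_s(x,x)-L_s(x,x)\le s^2\int_{W^c}|l_s(y-x)|^2\,dy. \tag{15}$$

A bounded family in $L^2$ has uniformly small tails if and only if its Fourier transforms are equicontinuous in $L^2$ under translations [Pe]. The latter property passes from $\varphi$ to $\varphi/(1-s\varphi)$, which is a uniformly Lipschitz function of $\varphi$. So (S) implies
$$\varepsilon(R):=\sup_{\theta,s}\int_{|y|>R}|l_s|^2\longrightarrow0\qquad(R\to\infty).$$

Differentiating in $s$ and using (15), we get
$$\log\det(1-UU^*)-n\int\log(1-\varphi)=\int_0^1\frac{ds}{s}\int_W(\tilde L_s-L_s)(x,x)\,dx=o(n). \tag{16}$$
This deterministic limit also appears in [PL].

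**Separated configurations.** We use an Ingham-type inequality. For each $r>0$ there is $\gamma_r>0$ such that $K[Y]\ge\gamma_r\,\mathrm{Id}$ for every finite $r$-separated set $Y$.

To prove it, take a Schwartz function $\chi$ with $\chi(0)=1$ and with $\hat\chi$ real and compactly supported. For $a$ large, depending only on $r$, the matrix $(\chi(a(x-y)))_{x,y\in Y}$ has off-diagonal absolute row sums at most $\frac12$. So it is at least $\frac12\mathrm{Id}$. By positivity and continuity, $\varphi_\theta\ge2\gamma_r\,a^{-d}\hat\chi(\cdot/a)$ for all $\theta$, if $\gamma_r$ is small. The inequality follows.

In particular, all our Gram determinants are positive on sets of distinct points. Put $F(Y)=\log\det\tilde L[Y]-\log\det L[Y]$. If $Y\subset W_R$ is $r$-separated and $R\ge r$, then $|Y|\le Cr^{-d}n$. Concavity of $\log\det$, the bound $L[Y]\ge K[Y]$ and (15) give
$$0\le F(Y)\le\operatorname{tr}\big(L[Y]^{-1}(\tilde L-L)[Y]\big)\le\gamma_r^{-1}\varepsilon(R)\,|Y|\le C_r\,\varepsilon(R)\,n. \tag{17}$$

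**Proof of (a).** Adding a point multiplies a Gram determinant by the squared distance from the new vector to the span of the others. By (14), adding a point therefore increases $F$ by an amount in $[0,\log(1/\delta)]$, however close it is to the other points.

Let $D(X)$ be the least number of points that must be deleted from $X$ to leave an $r$-separated subset of $W_R$. Then (17) gives
$$0\le\sup_\theta F(X)\le C_r\,\varepsilon(R)\,n+D(X)\log(1/\delta).$$
The statistic $D$ is 1-Lipschitz. Since $\rho^{(2)}\le k(0)^2$, we have $\mathbb ED\le Cr^dn+o(n)$.

Given $\varepsilon>0$, choose $r$ small and then $R$ large. By (4), $\mathbb P(\sup_\theta F(X)>\varepsilon n)\le5e^{-c(\varepsilon)n}$ for large $n$. Together with (16) and the Borel–Cantelli lemma, this proves (a).

**Proof of (b).** By (10),
$$\sup_{|\theta-\theta^*|\ge\varepsilon}\ell_n(\theta)-\ell_n(\theta^*)\le-2c\varepsilon^2n+O_{\mathbb P}(1).$$
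So (a) implies that every maximizer of $\tilde\ell_n$ is consistent.

We turn to $I_n$, working in Fourier variables with $\varphi=\varphi_{\theta^*}$. For real $g\in L^2$, put $D_g(x)=g(\omega)e^{-2\pi i\omega\cdot x}$ and $\sigma_n(g)^2=n^{-1}\mathbb ES_U(D_g)^2$. Then $u^{\top}I_nu=\sigma_n(g)^2$ for $g=u^{\top}\nabla_\theta\sqrt{\varphi_\theta}|_{\theta^*}$. By Lemma 5(b), the seminorms $\sigma_n$ are bounded by $C\|g\|_{L^2}$. So it suffices to prove that $\sigma_n(g)$ converges when $g$ is continuous with compact support.

For such $g$, apply Proposition 6 with $b=0$ and $A$ equal to multiplication by the bounded function $g/\sqrt\varphi$. The model $U^h$ is stationary with spectral density $(\sqrt\varphi+hg)^2$, and this family satisfies (S) for small $|h|$. It suffices to prove that $n^{-1}\mathbb E\log(p_{U^h}/p_U)$ converges for each small $h$. Indeed, (6) then gives $\limsup\sigma_n^2-\liminf\sigma_n^2\le C|h|$ for all small $h\neq0$.

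The Fredholm terms converge by (16). The remaining term is $\log\det L^h[X]-\log\det L^0[X]$. It changes by at most $C$ when a point is added, because the two matrices are Gram matrices of the same vectors for uniformly equivalent inner products.

Let $\mathcal Y$ be the stationary process of those points of the DPP on $\mathbb R^d$ that have no other point within distance $r$. Replacing $X$ by $Y=\mathcal Y\cap W_R$ changes the expectation by at most $Cr^dn+o(n)$. By (17), replacing $L$ by $\tilde L$ then changes it by at most $C_r\varepsilon(R)n$. Both errors can be made arbitrarily small multiples of $n$. So it remains to prove that $n^{-1}\mathbb E\log\det\tilde L^h[Y]$ converges for fixed $h,r,R$.

Order $\mathbb R^d$ lexicographically. For the Gram kernel $\tilde L^h$, let $v(x\mid S)$ be the squared distance from the vector at $x$ to the span of the vectors at $S$. Then
$$\log\det\tilde L^h[Y]=\sum_{x\in Y}\log v(x\mid\{y\in Y:y<x\}).$$
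The function $v$ decreases in $S$. It lies in $[\gamma_r,C]$ when $x\in\mathcal Y$ and $S\subset\mathcal Y\setminus\{x\}$.

For $t\le\infty$, let $v_t(x)$ be its value when $S$ consists of the predecessors of $x$ in $\mathcal Y$ within distance $t$. By stationarity, there are constants $\xi_t$ such that $\mathbb E\sum_{x\in\mathcal Y\cap B}\log v_t(x)=\xi_t|B|$ for bounded Borel sets $B$. By dominated convergence, $\xi_t\downarrow\xi_\infty$.

For $x\in W_{R+t}$, the summand above lies between $\log v_\infty(x)$ and $\log v_t(x)$. The other points contribute $o(n)$ in expectation. Hence the limit exists and equals $\xi_\infty$.

Thus $I_n$ converges. The limit is positive definite by Theorem 1(a). Interlacing two sequences of windows shows that it does not depend on the sequence. ∎

**Positivity cannot be dropped from (S).** Let $\varphi_\theta=\gamma1_B$ with $B$ a ball and $0<\gamma<1$, which is the Bessel model. Then $\tilde L=K/(1-\gamma)$, and (5) gives
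$$\tilde\ell_n(\theta)-\ell_n(\theta)\ge(|X|-n|B|)\log\frac1{1-\gamma}.$$
The approximation therefore has an error of order at least $n$ at every $\theta$ for which $|B|$ is smaller than the true intensity.
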